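# Instanton Floer homology is computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that computes the instanton Floer homology, with integer coefficients, of every integer homology 3-sphere and of every closed oriented 3-manifold with an admissible bundle. In particular, framed instanton homology is computable. The algorithm works directly with the perturbed anti-self-duality equation. It finds all critical points and all index-one instantons, with their signs. The same method computes the full Morse–Floer complex of semilinear strongly indefinite gradient equations.

## 1. Introduction

A Floer complex is generated by the critical points of a strongly indefinite functional. Its differential counts solutions of an ill-posed gradient equation. Van den Berg, Gameiro, Lessard and van der Vorst [BGLV] proposed computing such complexes by rigorous numerics. They certify individual critical points and their relative indices. Their method does not show that a list of critical points is complete, and it does not determine the differential. For that one must know that no connecting orbit has been missed.

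**Previous results.** The known general algorithms for Floer-type invariants replace the differential equation by a finite model. Heegaard Floer homology is computable by work of Sarkar–Wang [SW] and Manolescu–Ozsváth–Thurston [MOT]. Haim-Kislev and Karin [HK] approximate generating-function barcodes of Hamiltonian diffeomorphisms of $\mathbb R^{2n}$.

Floer's instanton homology [F] has been calculated for special families. These include Brieskorn spheres [FS] and, in the framed version over $\mathbb C$, almost-rational plumbings [ABDS] and many knot surgeries [BS]. To my knowledge no algorithm for general 3-manifolds was known, with any coefficients. The conjectured isomorphism with Heegaard Floer homology [KM2] concerns complex coefficients, and its analogue fails mod 2 [Bh].

**Results.** Let $Y$ be a closed connected oriented 3-manifold and $w\subset Y$ an oriented link. Call $(Y,w)$ *admissible* if either $w$ has odd intersection with some closed oriented surface, or $Y$ is an integer homology sphere and $w=\emptyset$. The instanton Floer homology $I_*(Y;\mathbb Z)_w$ is then defined [F, D]. It is graded by $\mathbb Z/8$, relatively in the first case.

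**Theorem A.** *There is an algorithm which, given a surgery diagram of an admissible pair $(Y,w)$, halts and outputs the graded abelian group $I_*(Y;\mathbb Z)_w$.*

There is no nondegeneracy or transversality hypothesis.

**Corollary.** *The framed instanton homology $I^\#(Y;\mathbb Z)$ of a closed connected oriented 3-manifold is computable. So is the dimension of the instanton knot homology $KHI(K)$ of a knot in $S^3$.*

*Proof.* The group $I^\#(Y)$ consists of four consecutive gradings of $I_*(Y\#T^3)_w$, where $w$ is a circle factor of $T^3$ [Sc]. The space $KHI(K)$ is the generalized $(+2)$-eigenspace of a degree-four operator with eigenvalues $\pm2$ on the Floer homology of an explicit admissible pair [KM3, §2]. It therefore has half the total dimension. ∎

**Theorem B**, in Section 4, computes the whole Morse–Floer complex of a Morse–Smale semilinear equation from an a priori bound. It applies to the Cauchy–Riemann problem of [BGLV].

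We claim no bound on running time. The algorithm of Theorem A contains finitely many absolute constants, from Uhlenbeck's theorem on the Euclidean unit ball. Any sufficiently conservative rational values will do, and we do not evaluate them.

**Method.** The compactness and transversality theorems of Floer theory are proved by contradiction and by Sard's theorem, so they supply no bounds. Three steps overcome this.

1. Transversality is never verified. It suffices to compute correctly from an oracle for a regular perturbation (Lemma 1).
2. We embed the trajectories in an explicit compact set of weak solutions, every point of which the classical theory can identify. Bubbles appear as jumps of a monotone function, and breaking is Conley's chain relation. A finite search then bounds how close a trajectory comes to bubbling or breaking (Section 8).
3. A scalar differential inequality turns these bounds into compactness in a strong norm. Finitely many Newton–Kantorovich balls then account for all trajectories (Sections 7 and 9).

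## 2. Effective tools

We use standard notions of computable analysis [W, P]. A *computable metric space* is a complete metric space with a dense sequence whose mutual distances are computable. A *name* of a point is a sequence of these dense points whose $n$th term is at distance less than $2^{-n}$ from it. A map is *computable* if an algorithm turns names into names.

A set is *effectively open* if it is an enumerable union of rational balls, and *effectively closed* if its complement is effectively open. A compact set is *effectively compact* if its finite covers by rational balls can be enumerated.

All our statements are uniform in their data and hold relative to any oracle. **The letter $C$ always denotes a constant computable from the data at hand.** We use three elementary facts.

**(E1)** Effective compactness is preserved by countable products, computable images, and intersection with effectively closed sets. Effectively compact sets are effectively closed. Projection along an effectively compact factor preserves effective closedness. Given an enumerated cover of an effectively compact set by effectively open sets, one can find a finite subcover. In particular, emptiness is semidecidable.

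**(E2)** If finite $\varepsilon$-nets for a set can be computed for all $\varepsilon$, then so can an effectively compact set containing it. Thus the Rellich and Arzelà–Ascoli theorems are effective.

**(E3)** Let $T$ be a linear operator on a space $X_1\subset X_0$ whose closed balls are effectively compact in $X_0$. Suppose $\|x\|_{X_1}\le C(\|Tx\|+\|x\|_{X_0})$. Suppose also that $\|Tx\|$ is the supremum of a computable sequence of functions on $X_0$; for differential operators, integrate by parts against test functions. Then $\nu=\inf\|Tx\|/\|x\|_{X_0}$ is *lower computable*, meaning that "$\nu>q$" is semidecidable. Indeed, $\nu>q$ says that the effectively compact set $\{\|x\|_{X_0}=1,\ \|Tx\|\le q\}$ is empty.

**Lemma 1 (generic data).** *Let $O'$ be a dense subset of an open rational ball $O$. Suppose an algorithm halts with a correct answer on every name of every point of $O'$. Then we can compute, without any name, an answer that is correct for some point of $O'$.*

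*Proof.* Run the algorithm in parallel on all finite sequences that begin a name of a point of $O$. These sequences can be enumerated. Abandon runs that ask for more input. Some run halts. The points of $O$ having a name that begins with its input form a nonempty open set, which meets $O'$. ∎

The next lemma is in the spirit of computational Conley theory [KMV].

**Lemma 2 (broken orbits).** *Let $\varphi$ be a computable homeomorphism of an effectively compact set $X$. Suppose that it has finitely many fixed points, that every orbit converges in both directions, and that a continuous function $\Lambda$ strictly increases along nonconstant orbits. Let $p\ne q$ be computable fixed points. Then the union $X(p,q)$ of the closures of all broken orbits from $p$ to $q$ is effectively compact.*

A *broken orbit* is a finite sequence of nonconstant orbits, each starting where the previous one ends.

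*Proof.* Write $x\rightsquigarrow x'$ if for every $\varepsilon>0$ there is an $\varepsilon$-chain $x=x_0,\dots,x_n=x'$ in $X$. This means $n\ge0$ and $d(\varphi x_i,x_{i+1})\le\varepsilon$.

Cover $X$ by $N_\varepsilon$ balls of diameter at most $\varepsilon$. In an $\varepsilon$-chain, jump from $x_i$ to the last point lying in the same ball as $x_{i+1}$. This gives a $2\varepsilon$-chain with at most $N_\varepsilon$ steps. The pairs joined by such short chains form an effectively compact set. The relation $\rightsquigarrow$ is the intersection of these sets over rational $\varepsilon$, so it is effectively closed.

It remains to show that $X(p,q)=\{x:p\rightsquigarrow x\rightsquigarrow q\}$. One inclusion is clear. For the other, suppose that $x\rightsquigarrow x'$ and that $x'$ is not in the closure of the forward orbit of $x$. Put $x^+=\lim\varphi^nx$. Choose a closed ball about $x^+$ containing neither $x'$ nor another fixed point.

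As $\varepsilon\to0$, the $\varepsilon$-chains from $x$ to $x'$ contain points tending to $x^+$. After such a point they remain in the ball for a number of steps tending to infinity, and then leave it. A subsequence of the exit points converges to some $z\ne x^+$ whose earlier iterates all lie in the ball. So the orbit of $z$ starts at $x^+$, and $z\rightsquigarrow x'$.

Repeat with $z$ in place of $x$. The process stops because $\Lambda(z^+)>\Lambda(x^+)$. Applying this to $p\rightsquigarrow x$ and to $x\rightsquigarrow q$ finishes the proof. ∎

A map $\Phi$ between computable Hilbert spaces is *effectively smooth* if $\Phi$ and $(x,\xi)\mapsto D\Phi(x)\xi$ are computable, and bounds and Lipschitz constants for $D\Phi$ on balls are computable.

**Lemma 3 (Newton test).** *Let $\Phi$ be effectively smooth. Suppose $\|D\Phi(x_0)^{-1}\|\le K$ and that $D\Phi$ is $C$-Lipschitz within distance $1$ of $x_0$. Put $r=\min(1,1/(2KC))$. On the $r$-ball about $x_0$, the map $\Phi$ is injective and has invertible derivative. If $2K\|\Phi(x_0)\|<r$, then $\Phi$ has a computable zero within $2K\|\Phi(x_0)\|$ of $x_0$.*

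*Proof.* The map $x\mapsto x-D\Phi(x_0)^{-1}\Phi(x)$ is $\frac12$-Lipschitz on the ball. This gives the zero, and also $\|x-x'\|\le2K\|\Phi x-\Phi x'\|$. So a search for approximate zeros computes it. ∎

## 3. Linear operators on the line

Let $L$ be an invertible self-adjoint operator on a computable real Hilbert space $H^0$. Suppose we are given finite-rank spectral projections $P_n$ with $|L|\ge n$ on $\ker P_n$. Suppose that orthonormal bases of their ranges, and the matrices of $L$ in these bases, are computable. Let $H^k$ have norm $\|L^kx\|$, and put
$$Z=L^2(\mathbb R,H^2),\qquad W=L^2(\mathbb R,H^3)\cap H^1(\mathbb R,H^2).$$
Then $\partial_t+L:W\to Z$ is an isometric isomorphism. We consider
$$D=\partial_t+L+S(t):W\to Z,\qquad \hat D=(D,\ell):W\to Z\oplus\mathbb R .$$
Here $\ell$ is the inner product with a computable element of $Z$. The path $S$ of operators on $H^2$ is norm continuous, has a known bound, and converges at a known rate to limits $S_\pm$. The map $(t,x)\mapsto S(t)x$ is computable.

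An end $L+S_\pm$ is *hyperbolic* if it is invertible and $S_\pm$ is symmetric for the $H^0$ product. By duality and interpolation, a symmetric operator bounded on $H^2$ has the same bound on $H^0$ and $H^1$. For hyperbolic ends, $\partial_t+L+S_\pm$ is therefore invertible and $D$ is Fredholm.

**Lemma 4.**

(a) *The number $\nu=\inf\|\hat D\xi\|/\|\xi\|_Z$ is lower computable.*

(b) *If the ends are hyperbolic, the index of $D$ is computable.*

(c) *Suppose we are given finitely many hyperbolic operators, and finitely many invertible $\hat D$ with ends among them. For a suitable coherent orientation, we can compute the sign of each vector $\xi\in\ker D$ with $\ell(\xi)=1$.*

Since $\|\xi\|_W\le\|D\xi\|_Z+C\|\xi\|_Z$, part (a) bounds $\|\hat D^{-1}\|$ whenever the inverse exists.

*Proof.* (a) We localize as in [LS]. At the cost of an arbitrarily small known error, assume that $S=S_\pm$ outside a compact interval and that $\ell$ is supported in that interval. Choose functions $\chi_j(t)=\chi_*(t/T-j)$ with $\sum\chi_j^2=1$, where $\chi_*$ has compact support and equals $1$ near $0$. Take $T$ so large that $\chi_0=1$ on the support of $\ell$.

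Let $\nu_j$ be the infimum over $\xi$ supported in $\operatorname{supp}\chi_j$. We have
$$\Big(\sum_j\|\hat D(\chi_j\xi)\|^2\Big)^{1/2}\le\|\hat D\xi\|+\frac CT\|\xi\|_Z,\qquad \sum_j\|\chi_j\xi\|_Z^2=\|\xi\|_Z^2 .$$
Hence $\min\nu_j-C/T\le\nu\le\min\nu_j$. Only a known finite set of $j$ needs to be considered, and each $\nu_j$ is lower computable by (E3).

(b), (c) Deform $(S,\ell)$ linearly to $(SP_n,\ell P_n)$, and then to $(P_nSP_n,\ell P_n)$. The first leg changes $\hat D$ by at most $C/n$ in norm. On the second leg the operator is block triangular with constant diagonal blocks. By (a) we can choose one $n$ for which all the operators $\partial_t+L+S_\pm$, and in (c) all the given $\hat D$, stay invertible throughout.

We arrive at the direct sum of a fixed invertible operator and an ordinary differential operator on the range of $P_n$. Let $U_\pm$ be the negative eigenspaces of $P_n(L+S_\pm)P_n$. The index is $\dim U_--\dim U_+$, as in [BGLV]. The determinant line is $\det U_-\otimes\det U_+^*$, compatibly with gluing. So orienting these spaces, one for each hyperbolic operator, defines a coherent orientation in the sense of [FH].

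After a further small perturbation, the matrix path is constant on each side of an interval $[-T,T]$ which supports $\ell$. For $x\in U_-$ let $\xi_x$ solve the ODE with $\xi_x(-T)=x$. The required sign is that of the determinant of the isomorphism
$$U_-\to\mathbb R\oplus U_+,\qquad x\mapsto\big(\ell(\xi_x),\ \mathrm{pr}_{U_+}\xi_x(T)\big).$$
This determinant is a nonzero computable number. ∎

Two coherent orientations differ by a change of signs of the generators, so they give isomorphic complexes.

From now on fix $\rho(t)=\frac12e^{-|t|}$ and an explicit smooth step function $\chi$, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$.

## 4. Semilinear equations

Let $N:H^2\to H^2$ be effectively smooth and the $H^0$-gradient of a computable function $\mathcal N$. Then
$$\dot u+Lu+N(u)=0\tag{1}$$
is the downward gradient equation of $\mathcal C(u)=\frac12\langle Lu,u\rangle+\mathcal N(u)$. A *connecting orbit* between equilibria $\alpha,\beta$ is a nonconstant solution in $\alpha+\chi(\beta-\alpha)+W$. The equation is *Morse–Smale* if all equilibria are hyperbolic and the linearization along every connecting orbit is onto.

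**Theorem B.** *There is an algorithm whose input is $L$, $N$, and a bound $R$ for the $H^4$ norm along all equilibria and connecting orbits. If (1) is Morse–Smale, it halts and returns all equilibria, their relative indices, and all index-one connecting orbits with their signs.*

*Proof.* The equilibria form an effectively compact subset of $H^3$. Apply the Newton test at a dense sequence of points, using (E3) to bound inverses. The balls on which it succeeds cover the equilibria. A finite subcover lists them, and the injectivity in Lemma 3 lets us delete repetitions. Lemma 4(b) gives the indices.

Let $X$ be the set of solutions with $\sup_t\|u(t)\|_{H^4}\le R$. Their time derivatives are bounded in $H^2$. So $X$ is effectively compact in $C(\mathbb R,H^3)$ with the locally uniform topology. By the gradient structure, each $u\in X$ tends to equilibria at both ends.

Put $v=\dot u$, $\mathcal H=L+DN(u)$ and $y=\|v\|_{H^0}^2$. Then
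$$y''=4\|\mathcal Hv\|^2-2\langle v,\dot{\mathcal H}v\rangle,\qquad\|\dot{\mathcal H}\|_{H^0\to H^0}\le C\|v\|_{H^2}.$$
We can therefore compute $\delta,\varrho>0$ such that $y''\ge\delta^2y$ while $u$ is within $\varrho$ of an equilibrium in $H^3$. On a ray where this holds, $u$ converges at a known exponential rate in $H^0$, and by interpolation in $H^3$. In particular each nonconstant $u\in X$ is a connecting orbit, so it has index at least one.

Let $\alpha,\beta$ have relative index one. Put
$$\mathcal E=\mathcal C(\alpha)-\mathcal C(\beta),\qquad\Lambda(u)=\int\rho(t)\big(\mathcal C(\alpha)-\mathcal C(u(t))\big)\,dt .$$
Apply Lemma 2 to the unit time shift. By additivity of the index, a broken orbit from $\alpha$ to $\beta$ has one piece. Hence $K=X(\alpha,\beta)\cap\{\Lambda=\mathcal E/2\}$ is effectively compact and consists of exactly one translate of each connecting orbit.

By (E1), find $\varepsilon>0$ such that $\varepsilon<\Lambda(u)<\mathcal E-\varepsilon$ for all $u\in X(\alpha,\beta)$ with $\operatorname{dist}(u(0),\{\alpha,\beta\})\ge\varrho$. Then find $T$ such that $\Lambda(u(\cdot-T))<\varepsilon$ and $\Lambda(u(\cdot+T))>\mathcal E-\varepsilon$ on $K$. The exponential estimates now hold for $|t|\ge T$. Together with (1), they make $K$ effectively compact in $\alpha+\chi(\beta-\alpha)+W$.

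The set $K$ is the zero set of $u\mapsto(\dot u+Lu+N(u),\ \Lambda(u)-\mathcal E/2)$. The derivative of this map has index zero and is invertible on $K$. List $K$ by the Newton test, using Lemma 4(a), and find the signs by Lemma 4(c). ∎

**The Cauchy–Riemann problem of [BGLV].** Consider
$$u_t=v_x+\psi(u),\qquad v_t=-u_x+v,\qquad \psi(u)=\lambda_1u-\lambda_2u^3,$$
with $u$ even, $v$ odd, and both $2\pi$-periodic in $x$. *Theorem B applies for all computable $\lambda_1,\lambda_2>0$ with $\sqrt{\lambda_1}\notin\mathbb Z$.*

Take $L(u,v)=(u-v_x,\,u_x-v)$, so that $L^2=1-\partial_x^2$, and $N=(-u-\psi(u),0)$. Eliminating $v$ gives
$$u_{tt}+u_{xx}-(1+\psi'(u))u_t+\psi(u)=0 .$$
By the maximum principle, $|u|\le\sqrt{\lambda_1/\lambda_2}$ on equilibria and connecting orbits. Inverting $\partial_t+L$ bounds the solution in $L^\infty(\mathbb R,H^0)$. Interior elliptic estimates then give a computable $R$.

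The equilibria are those of the Chafee–Infante problem and are hyperbolic [CI]. Transversality follows from the winding-number argument of [HWZ]. Suppose $\xi$ and $\zeta$ are nonzero elements of the kernel and cokernel, regarded as complex functions $u-iv$. At each end they are asymptotic to eigenfunctions with eigenvalues of opposite signs. In our symmetry class, winding numbers of eigenfunctions strictly increase with the eigenvalue. The similarity principle makes the winding of $\xi$ nonincreasing in $t$, and that of $\zeta$ nondecreasing. The limiting winding numbers would then satisfy
$$n_-(\zeta)>n_-(\xi)\ge n_+(\xi)>n_+(\zeta)\ge n_-(\zeta),$$
which is impossible.

## 5. The instanton complex

### 5.1 Quoted results

Let $E\to Y$ be the $U(2)$ bundle with $c_1(E)$ dual to $w$, and let $\mathfrak g=\mathfrak{su}(E)$. Connections $B=B_0+b$ induce a fixed connection on $\det E$, and $F_B$ denotes the trace-free curvature. The gauge group $\mathcal G$ consists of the determinant-one automorphisms. These are the unit sections of the quaternion bundle $\mathbb H=\mathbb R\oplus\mathfrak g$. The relation $g\cdot B=B'$ means $\nabla_{B_0}g=gb-b'g$. Unmarked norms of sections over $Y$ are $L^2$ norms.

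A *cylinder function* is
$$f(B)=\int_{D^2}h\big(\mathrm{Hol}_{q_1(\cdot,z)}B,\dots,\mathrm{Hol}_{q_l(\cdot,z)}B\big)\,\omega(z).$$
Here the $q_j:S^1\times D^2\to Y$ are immersions that agree near $\{1\}\times D^2$, the function $h$ is smooth and conjugation invariant, and $\omega$ is a bump form. Given a sequence $f_i$ with dense data, the perturbations $f_\pi=\sum\pi_if_i$ with sufficiently fast decaying coefficients form a Banach space $\mathcal P_0$ [KM1, §3.2].

Let $V$ be the $L^2$ gradient of $f_\pi$. The functional $\mathcal C=CS+f_\pi$ has gradient, Hessian and extended Hessian
$$G(B)=*F_B+V(B),\qquad\mathcal H_B=*d_B+DV(B),\qquad\hat{\mathcal H}_B(a,\phi)=(\mathcal H_Ba-d_B\phi,\,-d_B^*a).$$
Gauge invariance gives $d_B^*G(B)=0$. Let $\mu(B)$ be the number of strictly negative eigenvalues of $\hat{\mathcal H}_B$, defined relative to a fixed operator by spectral flow.

A connection $A=B(t)+\phi(t)\,dt$ on $\mathbb R\times Y$ is a *solution* if
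$$\dot B-d_B\phi+G(B)=0 .$$
This is the perturbed anti-self-duality equation. A smooth solution with $\phi=0$ is a *flow line*. Its *energy* is $\int\|\dot B\|^2dt$.

If $w\neq\emptyset$, call $\pi$ *small* when there are no reducible critical points. For a homology sphere, let $\sigma^2>0$ be the least eigenvalue of the Hodge Laplacian on 1-forms. Call $\pi$ small when $V$ is $\sigma/2$-Lipschitz on $L^2$. The trivial connection $\theta$ has $V(\theta)=0$ by equivariance. So a critical point $\theta+b$ with $d^*b=0$ satisfies
$$\sigma\|b\|\le\|db\|\le\tfrac\sigma2\|b\|+\|b\wedge b\|.\tag{2}$$
A reducible connection has a gauge with $d^*b=0=b\wedge b$. Thus for each perturbation $s\pi$, $0\le s\le1$, the only reducible critical orbit is that of $\theta$, and it is nondegenerate. This is the smallness that Floer's construction requires.

We quote the following from [F], [D, Chapters 2–5], [KM1, §3] and [ME].

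**(T1)** The components of $\mathcal G$ are classified by a degree in $\mathbb Z$. For an explicit constant $\tau>0$,
$$\mathcal C(g\cdot B)=\mathcal C(B)+\tau\deg g,\qquad\mu(g\cdot B)=\mu(B)+8\deg g .$$
The functions $f_i$ separate gauge orbits.

**(T2)** For $\pi\in\mathcal P_0$, critical points of class $H^1$ and solutions of class $W^{1,p}_{loc}$, $p>4$, are gauge equivalent to smooth ones.

**(T3)** In any open ball of small perturbations in $\mathcal P_0$, the *regular* perturbations are dense. They have these properties.

- There are finitely many critical orbits, and $\ker\mathcal H_\gamma\cap\ker d_\gamma^*=0$ at each critical point $\gamma$.
- Every finite-energy flow line converges exponentially in $C^\infty$ to critical points $\gamma_\pm$.
- If the flow line is nonconstant, then $\mu(\gamma_-)-\mu(\gamma_+)\ge1$.
- If this difference is one and the ends are irreducible, then $\partial_t+\hat{\mathcal H}_{B(t)}$ is onto.

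**(T4)** For regular small $\pi$, take the free abelian group on irreducible critical points modulo degree-zero gauge transformations, graded by $\mu$. Counting index-one flow lines modulo gauge and translation, with coherent signs, defines a differential. The homology is 8-periodic, and one period is $I_*(Y;\mathbb Z)_w$. For homology spheres the absolute grading is $\mu-\mu(\theta)-3$.

We also use three local facts about $SU(2)$ connections.

**(U1)** [Uh1] There are absolute constants $\kappa,c_0>0$ with the following property. A smooth connection on the closed unit ball of $\mathbb R^3$ or $\mathbb R^4$ with $\|F\|_{L^2}\le\kappa$ has a gauge $d+a$, smooth in the interior, with $d^*a=0$ and $\|a\|_{H^1}\le c_0$. In dimension three, suppose also that $\|\nabla_a^jF\|_{L^2}\le1$ for $j<k\le4$. Then interior elliptic estimates give $\|a\|_{H^k}\le c_0$ on the half ball.

**(U2)** [Uh2, Theorem 2.1; see also R] An $H^1_{loc}$ connection on a punctured 4-ball with $F\in L^2$ is gauge equivalent, near the puncture, to an $H^1$ connection in Coulomb gauge on a full ball.

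**(U3)** In dimension four, suppose $a\in H^1$, $d^*a=0$, and $F_a^+\in L^\infty$ for some smooth metric. Then $a\in W^{1,p}_{loc}$ for all $p<\infty$.

The last fact is the standard argument of [DK, §4.4]. On small balls $a$ is small in $L^4$, so $d^*+d^++(a\wedge\cdot)^+$ is a small perturbation of an elliptic operator on both $W^{1,2}$ and $W^{1,3}$. Hence $a\in W^{1,3}_{loc}$, and one bootstraps.

### 5.2 An effective model

Call a function *computably smooth* if all its derivatives are uniformly computable. Realize the links of the surgery diagram with computably smooth tubular neighbourhoods, and glue in the solid tori by linear maps of collars. This gives a finite computably smooth atlas of $Y$. The angle around $w$ gives transition functions for $E$. A partition of unity gives a metric and a connection $B_0$.

An *elementary section* is a finite sum of fixed cutoff functions times rational polynomials in the charts. Elementary sections are dense in $C^\infty$, and they make the Sobolev spaces computable. The Sobolev, interpolation and $L^2$ elliptic constants of $Y$ are computable, since they follow from the Euclidean ones by partition of unity and integration by parts.

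Let $L_0$ be the unperturbed extended Hessian at $B_0$. We can compute $(L_0-i)^{-1}x$ by searching for an elementary approximate solution. By Rellich's theorem this resolvent is an effective norm limit of finite-rank operators. So its eigenvalues are computable, as are the spectral projections of $L_0$ for bounded intervals with endpoints off the spectrum. The same reasoning computes $\sigma$. Let $L$ be an invertible rational shift of $L_0$. It satisfies the assumptions of Section 3, and its spaces $H^k$ are the Sobolev spaces.

For the $f_i$ we take an enumerable dense family with computably smooth data, built from rational polynomials and cutoff functions.

**Lemma 5.** *Each $f=f_i$ and its gradient $V$ satisfy the following.*

(a) *For $n\le3$ and $\sum1/p_j=1$, we have $|D^nf(B)(a_1,\dots,a_n)|\le C\prod\|a_j\|_{L^{p_j}}$, uniformly in $B$. In particular $V$ is bounded in $L^\infty$ and Lipschitz on $L^2$.*

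(b) *For $1\le k\le4$, we have $\|V(B)\|_{H^k}\le C(1+\|b\|_{H^k})^k$. For $2\le k\le4$ the same bound holds for $DV(B)$ and $D^2V(B)$ acting on $H^k$. Also*
$$\|DV(B)a\|_{H^1}\le C\big(\|a\|_{H^1}+\|b\|_{H^1}\|a\|_{L^\infty}\big).$$

(c) *The maps $f$ and $V$ are computable on $L^2$, and $V$ is effectively smooth on $H^2$. Under $H^1$ gauge transformations, $f$ is invariant and $V$ is equivariant.*

*Proof.* Compare [KM1, §3.2]; the point here is that the constants are computable. Parallel transport $u(s,z)$ along $q_j(\cdot,z)$ solves a linear ODE in $s$ and is unitary. By Duhamel's formula, its $n$th derivative with respect to $B$ is bounded by $C\prod_m\int|q_j^*a_m|\,ds$. Hölder's inequality gives (a).

The gradient $V$ is the push-forward of $\omega$ times the parallel transport of the gradient of $h$. The $s$-derivatives of $u$ are given by the ODE, and its $z$-derivatives by Duhamel's formula. So a $k$th spatial derivative of $V$, $DV(a)$ or $D^2V(a,a')$ is bounded by an explicit sum of products. The factors are derivatives of $b,a,a'$, or loop integrals of their absolute values. The total order is at most $k$, and at most $k$ factors involve $b$. The Hölder and Gagliardo–Nirenberg inequalities give (b).

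On elementary sections all these maps are computed by solving ODEs, and the Lipschitz bounds extend the computation. Finally, an $H^1$ gauge transformation is absolutely continuous on almost every loop, so it acts on parallel transport in the usual way. ∎

Choose computable integers $c_i$ that dominate these constants and $\sup|f_i|$. Let $\mathcal P$ be the space with norm $\sum c_i|\pi_i|$. We may take the weights of $\mathcal P_0$ larger, so that $\mathcal P_0$ embeds densely in $\mathcal P$. Given a name of $\pi\in\mathcal P$, Lemma 5 holds for $f_\pi$.

## 6. Critical points

**Lemma 6 (a global gauge).** *Let $1\le k\le4$. If $B$ is smooth and $\sum_{j<k}\|\nabla_B^jF_B\|\le R$, then some $g\in\mathcal G$ has $\|g\cdot B-B_0\|_{H^k}\le C(R)$.*

*Proof.* By scaling and (U1), we can compute a cover by balls $U_i$ that carry gauge transformations $g_i$ with $\|g_i\cdot B-B_0\|_{H^k(U_i)}\le C$. After shrinking the balls slightly, $g_ig_j^{-1}$ is bounded in $H^{k+1}$ on overlaps. We patch by averaging, in the manner of [HL].

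Choose computably smooth sections $\zeta_1,\dots,\zeta_n$ of $\mathbb H$, with $\zeta_m$ supported in some $U_{i(m)}$. Arrange that at each point four of them, with the same $i(m)$, are orthonormal. For $x\in[-1,1]^n$ put
$$s=\sum_m x_m\zeta_mg_{i(m)} .$$
Each term of $sg_j^{-1}$ is bounded in $H^{k+1}(U_j)\subset W^{1,6}$. So $|\nabla|s||\le\Gamma$ for a function $\Gamma\ge1$ that is independent of $x$ and has $\|\Gamma\|_{L^6}\le C$.

At each point of $Y$ we have $\int|s|^{-15/4}dx\le C$, because $15/4<4$. By Fubini's theorem some $x$ satisfies
$$\int_Y|s|^{-15/4}\,\Gamma^{7/2}\le C .$$
Then $(|s|^2+\varepsilon)^{-1/28}$ is bounded in $W^{1,7/2}\subset L^\infty$, uniformly in $\varepsilon$. Hence $|s|\ge1/C$. Put $g=s/|s|$. Each $gg_j^{-1}$ is bounded in $H^{k+1}(U_j)$, which proves the claim. ∎

**Reduction to regular perturbations.** We can compute a ball $O$ about $0$ in $\mathcal P$ that consists of small perturbations. For homology spheres this follows from Lemma 5(a).

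If $w\ne\emptyset$, consider the pairs $(B,\xi)$ where $B$ lies in the $H^1$ ball of Lemma 6 for $R=1$, and $\xi$ is a section of $\mathfrak g$ with $d_B\xi=0$ and $\|\xi\|=1$. They form an effectively compact subset of $L^4\times L^2$. Admissibility gives $F_B\ne0$ on this set. So (E1) yields a positive lower bound for $\|F_B\|$ over all reducible connections. Choose $O$ so that $\|V\|$ stays below it.

By (T3) and Lemma 1, it now suffices to compute Floer homology from a name of a regular $\pi\in O\cap\mathcal P_0$. **We fix such a name as an oracle.**

For a base point $\bar B$, define a map $H^3\to H^2$ by
$$\Phi_{\bar B}(B,\phi)=\big(G(B)-d_B\phi,\ -d_{\bar B}^*(B-\bar B)\big).$$
Since $G(B)\perp d_B\phi$, a zero has $G(B)=0=d_B\phi$. If the derivative there is invertible, then $B$ is irreducible and $\phi=0$. We record three properties, which will recur on the cylinder. For now "solution" means irreducible critical point in $H^3$, and infinitesimal gauge transformations $\xi$ lie in $H^4$.

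(i) The map $(\xi,B)\mapsto e^\xi\cdot B$ is effectively smooth. At a solution, $d_B^*d_B$ is invertible, with a bound computable from $B$.

(ii) The map $\Phi$ is effectively smooth in its base point and argument. Its derivative has index zero, and its least stretching factor $\nu$ is lower computable. The derivative is invertible when base point and argument are the same solution.

(iii) There is an enumerable family of computable gauge transformations whose closure contains every gauge transformation between solutions.

Here (i) and (ii) follow from (E3) and (T3). For (iii), take $s/|s|$ with $s$ an elementary nowhere-zero section of $\mathbb H$.

**Lemma 7.** *Properties (i)–(iii) imply the following.*

(a) *From a solution $B$ we can compute $\varrho(B)>0$ such that every solution within $\varrho(B)$ of $B$ has the form $e^\xi\cdot B$.*

(b) *We can enumerate smooth computable solutions $B_j$ such that every solution has the form $e^\xi\cdot B_j$.*

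(c) *Gauge equivalence of $B_i$ and $B_j$ is decidable.*

*Proof.* (a) Let $B'$ be a solution at small distance $d$ from $B$. Apply Lemma 3 to $\xi\mapsto d_B^*(e^\xi\cdot B'-B)$, whose derivative at $0$ is $-d_B^*d_{B'}$. We obtain a zero $\xi$ of norm at most $Cd$. Then $e^\xi\cdot B'$ is a zero of $\Phi_B$ within $Cd$ of $B$. By the injectivity in Lemma 3 it equals $B$. All thresholds used are computable.

(b) Run the Newton test for $\Phi_{\bar B}$ at $\bar B$, for a dense sequence of smooth $\bar B$. The zeros it finds are smooth by elliptic regularity. As $\bar B$ tends to a solution $B$, the test eventually succeeds and its zero tends to $B$. Now use (a).

(c) To recognize equivalence, search the family (iii) for $g$ with $g\cdot B_i$ within $\varrho(B_j)$ of $B_j$. To recognize inequivalence, note that the unit sections $g$ with $\nabla_{B_0}g=gb_i-b_jg$ form an effectively compact subset of $L^2_{loc}$. Its emptiness is semidecidable. ∎

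Part (a) also holds at $\theta$. Take $\xi$ of mean zero, and use (2) in place of the injectivity of $\Phi_B$.

**Proposition 8.**

(a) *We can compute a list of smooth representatives $\gamma$ of all critical orbits, as points of $H^3$ with known $H^4$ bounds. We can compute $\mu(\gamma)$, and representatives with any prescribed value of $\mu$ in the same class mod 8.*

(b) *For each $\varepsilon>0$ we can compute $\eta(\varepsilon)>0$ with the following property. Every smooth $B$ with $\|G(B)\|\le\eta(\varepsilon)$ has a gauge in which $\|B-\gamma\|_{L^4}<\varepsilon$ and $|\mathcal C(B)-\mathcal C(\gamma)|<\varepsilon$ for some listed $\gamma$.*

*Proof.* (a) At a critical point, $F_B=-*V(B)$ is bounded. Lemma 6 gives a gauge with an $H^1$ bound. Given a gauge with an $H^k$ bound, $k\le3$, Lemma 5 bounds $\nabla_B^jF_B$ for $j\le k$. Lemma 6 then gives a gauge with an $H^{k+1}$ bound.

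So every critical orbit meets a known ball in $H^4$. The critical points in this ball form an effectively compact subset of $H^3$. It is covered by the sets $\{B:\|g\cdot B-B_j\|_{H^3}<\varrho(B_j)\}$, where $g$ runs through (iii) and $\theta$, if present, is included among the $B_j$. Find a finite subcover and delete repetitions.

The elliptic equation $\Phi_{\bar B}=0$ bounds the listed points in $H^4$. Lemma 4(b) computes $\mu$. For $\theta$, apply it to $\hat{\mathcal H}_\theta+\sigma/4$, since the nonzero eigenvalues of $\hat{\mathcal H}_\theta$ have modulus at least $\sigma/2$. Other values of $\mu$ are reached by searching through (iii).

(b) By Lemma 6 we may assume that $B$ lies in a known $H^1$ ball. This ball is effectively compact in $L^4$, and $\mathcal C$ is computable on it in that topology. By (T2) it is covered by the effectively open sets $\{\|G(B)\|>1/n\}$ and
$$\{\|g\cdot B-\gamma\|_{L^4}<\varepsilon,\ |\mathcal C(g\cdot B)-\mathcal C(\gamma)|<\varepsilon\}.$$
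A finite subcover gives $\eta(\varepsilon)$. ∎

## 7. A differential inequality

For a flow line put $v=\dot B$ and $y(t)=\|v(t)\|^2$.

**Lemma 9.** *We can compute $C$ and $\hbar,\eta,\delta>0$ such that every flow line satisfies:*

(a) $y''\ge\|\nabla_Bv\|^2-C(y+y^3)$;

(b) *if $r\le1$ and $m=\int_{t-r}^{t+r}y\le\hbar$, then $y(t)\le Cm/r$;*

(c) $y''\ge\delta^2y$ *wherever $y\le\eta^2$.*

*Proof.* We have $\dot v=-\mathcal H_Bv$ and $d_B^*v=0$. By Lemma 5(a),
$$y''=4\|\mathcal H_Bv\|^2-2D^3\mathcal C(v,v,v)\ge4\|\mathcal H_Bv\|^2-C\|v\|_{L^3}^3.\tag{3}$$

(a) Since $|F_B|\le|v|+C$, the Weitzenböck formula gives
$$\|\nabla_Bv\|^2\le2\|\mathcal H_Bv\|^2+Cy+C\|v\|_{L^3}^3 .$$
The Hölder, Kato and Sobolev inequalities give
$$\|v\|_{L^3}^3\le\|v\|^{3/2}\|v\|_{L^6}^{3/2}\le Cy^{3/4}\big(\|\nabla_Bv\|^2+y\big)^{3/4}.$$
Insert both estimates in (3) and use Young's inequality.

(b) We use Heinz's argument. Let $s_0$ maximize $(r-|s-t|)y(s)$ on $[t-r,t+r]$. Put $y_0=y(s_0)$ and $2d=r-|s_0-t|$, so that $ry(t)\le2dy_0$. We may assume this is positive. On $|s-s_0|\le d$ we have $y\le2y_0$, and so $y''\ge-Cy_0(1+y_0)^2$. Hence for $0<p\le d$,
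$$y_0\le\frac m{2p}+Cp^2y_0(1+y_0)^2 .$$
Choose $k_0\le1$ with $Ck_0^2\le\frac12$, and take $p=\min(d,\,k_0/(1+y_0))$. Then $py_0\le m$.

If $p=d$, we get $ry(t)\le2m$. Otherwise $k_0y_0/(1+y_0)\le m$. With $\hbar=k_0/2$ this forces $y_0\le1$, and then $ry(t)\le y_0\le2m/k_0$.

(c) By (E3) and (T3), at each listed critical point $B=\gamma$ we have
$$\|a\|_{L^4}\le C(\|\mathcal H_Ba\|+\|d_B^*a\|).$$
This estimate is gauge invariant. By Lemma 5(a) it persists, with $2C$, under a computably small $L^4$ change of $B$. By Proposition 8(b) it holds when $y\le\eta^2$, for a computable $\eta$. Then
$$\|v\|_{L^3}^3\le\|v\|\,\|v\|_{L^4}^2\le C\eta\|\mathcal H_Bv\|^2 .$$
After decreasing $\eta$, (3) gives $y''\ge2\|\mathcal H_Bv\|^2\ge\delta^2y$. ∎

By (b) and (c), a flow line whose energy is below a computable threshold has $y$ bounded and $y''\ge\delta^2y$ on all of $\mathbb R$. It is therefore constant.

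## 8. Excluding bubbling and breaking

Fix irreducible critical points $\alpha,\beta$ from Proposition 8 with $\mu(\alpha)-\mu(\beta)=1$. Put $\mathcal E=\mathcal C(\alpha)-\mathcal C(\beta)$. We can verify either that $\mathcal E$ is below the threshold just found, in which case there is nothing to count, or that $\mathcal E>0$. Assume the latter.

For a flow line starting at $\alpha$, put $M_B(t)=\mathcal C(\alpha)-\mathcal C(B(t))=\int_{-\infty}^ty$. Let $\mathcal T$ be the set of flow lines with
$$B(-\infty)=\alpha,\qquad B(+\infty)=h\cdot\beta\ \text{ with }\deg h=0,\qquad\int\rho M_B=\mathcal E/2 .$$
The last condition fixes the translation. So $\mathcal T$ is the set that the differential counts.

**Proposition 10.** *Given $\varepsilon>0$, we can compute $r\in(0,1]$ and $T$ such that every $B\in\mathcal T$ has energy less than $\varepsilon$ on each interval of length $2r$ and on each ray $\pm t\ge T$.*

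*Proof.* **Step 1: a compact set of paths.** We construct an effectively compact set $\mathcal K\subset C(\mathbb R,L^2)$, in the locally uniform topology. It will contain a constant gauge transform of every flow line of energy at most $\mathcal E$.

Some $t_0\in[0,1]$ has $y(t_0)\le\mathcal E$. By Lemma 6 we may assume $\|b(t_0)\|_{H^1}\le C$. Also $\|b(t)-b(s)\|^2\le\mathcal E|t-s|$.

Divide $[-n,n]$ into intervals $J$ of length $r$. Call $J$ *bad* if the concentric interval $5J$ carries energy greater than $\hbar$. At most $5\mathcal E/\hbar$ intervals are bad. They contribute at most $C\sqrt r$, in $L^2$, to $b(t)-b(t_0)=\int_{t_0}^tv$.

For any other $J$, Lemma 9(b) gives $y\le C/r$ on $3J$. Integrating Lemma 9(a) against a cutoff function gives $\int_J\|\nabla_Bv\|^2\le C(r)$. Moreover,
$$\|\nabla_{B_0}v\|_{L^{3/2}}\le C\|\nabla_Bv\|+C\|b\|\,\|v\|_{L^6}\le C(n)\big(\|\nabla_Bv\|+\|v\|\big).$$
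So for $|t|\le n$, the form $b(t)$ is within $C\sqrt r$ of a ball of radius $C(n,r)$ in $W^{1,3/2}(Y)$. That space embeds compactly in $L^2$. Now (E2) gives $\mathcal K$.

**Step 2: weak solutions.** Following Sedlacek [Se], we record where Uhlenbeck gauges exist. Consider rational coordinate balls $U\subset\mathbb R\times Y$ of radius at most $r_0$. Rescale $U$ to unit size, and let $a$ be the trace-free connection form of the path $B\in\mathcal K$ on it. Call $U$ *good* if there are $g\in H^1(U,SU(2))$ and $a'$ with
$$dg=ga-a'g,\qquad d^*a'=0,\qquad\|a'\|_{H^1}\le c_0 .$$
The first equation bounds $dg$ in $L^2$, so $(g,a')$ ranges over an effectively compact subset of $L^2\times L^2$. By (E1), goodness of $U$ is an effectively closed condition on $B$.

A flow line has four-dimensional curvature at most $C(|v|+1)$. By (U1) we can compute $r_0,\varepsilon_0>0$ such that, for a flow line, $U$ is good whenever $\int_U|v|^2\le\varepsilon_0$. Fix an integer $n_0>\mathcal E/\varepsilon_0$.

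Let $\Sigma$ be the discrete set of numbers $\mathcal C(\alpha)-\mathcal C(\gamma)+\tau j$, with $\gamma$ listed and $j\in\mathbb Z$. By Lemma 9(b), compute $m_k>0$ such that energy less than $m_k$ on $[t-1,t+1]$ forces $y(t)\le\eta(1/k)^2$.

Let $\mathcal M$ be the set of nondecreasing functions $\mathbb R\to[0,\mathcal E]$. It is effectively compact in $L^1(\rho\,dt)$. A *weak solution* is a pair $(B,M)\in\mathcal K\times\mathcal M$ satisfying:

- **(W1)** $\dot B+*F_B+V(B)=0$ in the sense of distributions.
- **(W2)** $\|B(t)-B(s)\|^2\le(t-s)(M(t)-M(s))$ for almost all $s<t$.
- **(W3)** Among any $n_0$ balls with disjoint closures, at least one is good.
- **(W4)** For all $k$ and almost all $t$, either $M(t+1)-M(t-1)\ge m_k$ or $\operatorname{dist}(M(t),\Sigma)\le1/k$.

These conditions are effectively closed. For (W1), pair with a dense sequence of test forms. For (W3), note that disjointness of closures is semidecidable. Conditions (W2) and (W4) say that certain computable integrals of nonnegative functions vanish. So the weak solutions form an effectively compact set.

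For $B\in\mathcal T$, every translate of $(B,M_B)$ becomes a weak solution after a constant gauge transformation of its first entry. Here (W4) follows from Proposition 8(b) and (T1). The same holds for the constant pairs $(\alpha,0)$ and $(\beta,\mathcal E)$.

**Step 3: regularity of weak solutions.** *For every weak solution $(B,M)$ there is a flow line $B'$ with*
$$f_i(B'(t))=f_i(B(t))\ \text{ for all }i,t,\qquad\|\dot B'\|^2dt\le dM.\tag{4}$$

By (W2), $\dot B\in L^2$ and $\|\dot B\|^2dt\le dM$. By (W1), the four-dimensional curvature of $B$ is locally $L^2$, and its self-dual part is bounded.

By (W3), the set $\mathcal Z$ of points lying in no good ball has fewer than $n_0$ elements. On a good ball we have $F_{a'}=gF_ag^{-1}$. The usual computation is valid because $g\in H^1\cap L^\infty$ and $a'\in H^1$. By (U3), $a'\in W^{1,p}_{loc}$ for all $p$. The transition functions between these gauges are then in $W^{2,p}_{loc}$.

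We obtain a $W^{1,p}_{loc}$ connection on a bundle over $(\mathbb R\times Y)\setminus\mathcal Z$, with curvature square integrable near $\mathcal Z$. An $SU(2)$ bundle on a punctured 4-ball is trivial. So (U2) and (U3) extend the bundle and the connection across $\mathcal Z$.

The extended bundle has determinant $\det E$. Since $SU(2)$ is 2-connected and $\mathbb R\times Y$ retracts to a 3-complex, it is isomorphic to $E$ by an isomorphism of determinant one. Thus $g\cdot B$ is of class $W^{1,p}_{loc}$ on $\mathbb R\times Y$, for a gauge transformation $g$ that is $H^1_{loc}$ off $\mathcal Z$.

For almost every $t$ we have $g(t)\in H^1(Y)$. By Lemma 5(c), $g\cdot B$ is a solution. By (T2) it is gauge equivalent to a smooth solution, and hence to a flow line $B'$. Gauge invariance and continuity in $t$ give (4).

**Step 4: the dynamical system.** By search, find finitely many $f_i$ that separate the critical orbits. Write $c:L^2\to\mathbb R^l$ for the resulting map. The *shadow* of a weak solution $(B,M)$ is $(c\circ B,M)$.

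Let $X$ be the set of pairs all of whose integer translates are shadows. By (E1) it is effectively compact, and the unit shift is a computable homeomorphism of $X$. We check the hypotheses of Lemma 2.

The function $\Lambda=\int\rho M$ strictly increases under the shift unless $M$ is constant. If $M$ is constant, its value lies in the finite set $\Sigma\cap[0,\mathcal E]$ by (W4). In that case (4) shows that $c\circ B$ is one of the constants $c(\gamma)$. So there are finitely many fixed points. Every orbit converges in both directions, by (4), (T3) and the monotonicity of $M$.

Put $p=(c(\alpha),0)$ and $q=(c(\beta),\mathcal E)$. By Lemma 2, the set
$$K=X(p,q)\cap\{\Lambda=\mathcal E/2\}$$
is effectively compact. It contains the shadows of all elements of $\mathcal T$.

Consider a broken orbit from $p$ to $q$ with $m$ pieces. Let $\Delta_j>0$ be the total increase of $M$ on the $j$th piece, so that $\sum\Delta_j=\mathcal E$. Step 3 gives flow lines $B^j$ of energy at most $\Delta_j$. Since $c$ separates critical orbits, constant gauge transformations join them into a chain from $\alpha$ to some $g\cdot\beta$.

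By (T1), the chain has total energy $\mathcal E-\tau\deg g$ and total index $1-8\deg g$. The energy is at most $\mathcal E$, so $\deg g\ge0$. The index is nonnegative by (T3), so $\deg g=0$.

Hence each $B^j$ has energy exactly $\Delta_j$ and is nonconstant. By (T3), $m=1$. Equality of total masses in (4) then gives $dM=\|\dot B^1\|^2dt$. **So every $M$ occurring in $K$ is continuous, with limits $0$ and $\mathcal E$.**

**Step 5: the search.** For rational $r\in(0,1]$ put $M_j=r^{-1}\int_{jr}^{(j+1)r}M$. For a positive integer $n$, consider the effectively open conditions
$$M_{-n}<\varepsilon,\qquad M_n>\mathcal E-\varepsilon,\qquad M_{j+4}-M_j<\varepsilon\quad(|j|\le n+4).$$
By monotonicity they imply the desired energy bounds, with $T=(n+1)r$. By Step 4 they cover $K$ as $r$ and $n$ vary. Find a finite subcover, and take its least $r$ and greatest $T$. ∎

## 9. Counting the instantons

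### 9.1 Strong bounds

Let $B\in\mathcal T$. Proposition 10 and Lemma 9(b) give $y\le C$ everywhere, and $y\le\eta^2$ outside a computable interval. Lemma 9(c) and the maximum principle then give $y(t)\le Ce^{-\delta|t|}$.

Write $I_t=[t,t+1]$. We claim that for $1\le k\le4$,
$$\|v\|_{L^2(I_t,H^k)}\le Ce^{-\delta|t|/2},\qquad\sup_t\|b(t)\|_{H^k}\le C.\tag{5}$$
The second bound follows from the first, since $B(t)=\alpha+\int_{-\infty}^tv$.

Integrating Lemma 9(a) against a cutoff function gives $\int_{I_t}\|\nabla_Bv\|^2\le Ce^{-\delta|t|}$. Hence $\int\|v\|_{L^6}\,dt\le C$, and $\sup\|b\|_{L^6}\le C$. Since
$$\|\nabla_{B_0}v\|\le\|\nabla_Bv\|+C\|b\|_{L^6}\|v\|_{L^3},$$
we obtain (5) for $k=1$.

For the induction, write $(\partial_t+\hat{\mathcal H}_B)(v,0)=0$ as $(\partial_t+L)v=-S_Bv$. Assume (5) for $k$. By Lemma 5(b),
$$\|S_Bv\|_{H^1}\le C\|v\|_{H^1}^{1/2}\|v\|_{H^2}^{1/2}\quad(k=1),\qquad\|S_Bv\|_{H^k}\le C\|v\|_{H^k}\quad(k=2,3).$$
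The first estimate uses $\|v\|_{L^\infty}+\|v\|_{W^{1,3}}\le C\|v\|_{H^1}^{1/2}\|v\|_{H^2}^{1/2}$. Now apply the identity
$$\|\xi\|_{L^2H^{k+1}}^2+\|\dot\xi\|_{L^2H^k}^2=\|(\partial_t+L)\xi\|_{L^2H^k}^2$$
to $v$ times a cutoff function in $t$. When $k=1$, absorb the $H^2$ term on the left. This proves (5) for $k+1$, together with the same decay for $\dot v$ in $L^2(I_t,H^k)$.

Write $B$ in the form
$$A(h,a)=\alpha+\chi(h\cdot\beta-\alpha)+a,\qquad h\cdot\beta=B(+\infty).$$
The equation for $\nabla_{B_0}h$ and the $H^4$ bounds on $\beta$ and $B(+\infty)$ give $\|h\|_{H^5}\le C$. The bounds above give known exponential decay of $a$ in $L^2(I_t,H^4)\cap H^2(I_t,H^2)$. By (E2), the pairs $(h,a)$ lie in an effectively compact subset of $H^4\times W$.

Call a solution $A=B(t)+\phi\,dt$ *normalized* if
$$\Lambda(A):=\int\rho(t)\big(\mathcal C(\alpha)-\mathcal C(B(t))\big)\,dt=\mathcal E/2 .$$
Impose the effectively closed conditions that $|h|=1$, that $\mathcal C(h\cdot\beta)=\mathcal C(\beta)$, and that $A(h,a)$ is a normalized solution. The second condition says $\deg h=0$. We obtain an effectively compact set $\mathcal T'\subset H^4\times W$ that represents every element of $\mathcal T$.

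### 9.2 Local structure

Let $\mathcal A=\alpha+\chi(\beta-\alpha)+W$. Infinitesimal gauge transformations now lie in
$$W'=L^2(\mathbb R,H^4)\cap H^2(\mathbb R,H^2).$$
For $\bar A\in\mathcal A$ define $\Phi_{\bar A}:\mathcal A\to Z\oplus\mathbb R$ by
$$\Phi_{\bar A}(A)=\big(\dot B-d_B\phi+G(B),\ -d_{\bar A}^*(A-\bar A),\ \Lambda(A)-\mathcal E/2\big).$$
We check properties (i)–(iii) of Section 6 for the normalized solutions in $\mathcal A$.

(i) Since $W'\subset C_b(\mathbb R,H^3)\cap C^1_b(\mathbb R,H^2)$, the $\mathbb H$-valued version of $W'$ is a Banach algebra and that of $W$ is a module over it. So the gauge action is effectively smooth.

Outside a computable interval, $A$ is uniformly close to the irreducible connections $\alpha$ and $\beta$. There $\|\xi(t)\|\le C\|d_{B(t)}\xi(t)\|$. Across that interval, integrate $|\partial_t|\xi||\le|d_A\xi|$. This gives $\|\xi\|_{L^2}\le C\|d_A\xi\|_{L^2}$ on $\mathbb R\times Y$. Elliptic estimates then show that $d_A^*d_A:W'\to L^2(\mathbb R,H^2)$ is invertible, with a computable bound.

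(ii) Effective smoothness follows from Lemma 5 and the inclusion $W\subset C_0(\mathbb R,H^2)$. The derivative is an operator $\hat D$ as in Section 3, with ends $\hat{\mathcal H}_\alpha$ and $\hat{\mathcal H}_\beta$. It has index zero, and Lemma 4(a) applies.

As in the proof of Lemma 7(a), a solution $A$ can be put in Coulomb gauge relative to a nearby smooth connection, and it is then smooth. So at $\bar A=A$, (T3) shows that $D$ is onto with one-dimensional kernel. The kernel is spanned by the translation vector $(-G(B),0)$, and
$$D\Lambda(-G(B),0)=\int\rho\,\|G(B)\|^2dt>0.\tag{6}$$
Hence $\hat D$ is invertible.

(iii) Since $\alpha$ and $\beta$ are irreducible, a gauge transformation between elements of $\mathcal A$ has the form $\pm(1-\chi)\pm\chi+u$ with $u\in W'$ quaternion valued. Take the pointwise normalizations of such sections, with $u$ in a dense sequence of compactly supported, computably smooth sections.

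Lemma 7 therefore provides normalized solutions $A_j\in\mathcal A$, radii $\varrho(A_j)$, and a test for gauge equivalence.

### 9.3 Proof of Theorem A

For $u$ in that dense sequence and $(h,a)\in\mathcal T'$, put $s=1-\chi+\chi h^{-1}+u$. Consider the effectively open conditions
$$\inf|s|>0,\qquad\big\|(s/|s|)\cdot A(h,a)-A_j\big\|_W<\varrho(A_j).$$

These cover $\mathcal T'$ as $u$ and $j$ vary. Indeed, since $\deg h=0$, there is a path $g(t)$ from $1$ to $h^{-1}$ that is constant for large $|t|$. Then $g\cdot A(h,a)$ is a normalized solution in $\mathcal A$. By Lemma 7(b) it equals $e^\xi\cdot A_j$ for some $\xi$ and $j$. The transformation $e^{-\xi}g$ has the form $1-\chi+\chi h^{-1}+u$ with $u\in W'$, and we approximate $u$.

Find a finite subcover and delete equivalent $A_j$. By Lemma 7(a), every element of $\mathcal T$ is gauge equivalent to one of the remaining $A_j$. Conversely, each $A_j$ gives an element of $\mathcal T$ in temporal gauge. So we have listed every index-one instanton from $\alpha$ to $\beta$ exactly once.

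Do this for all pairs of generators of relative index one with $-1\le\mu\le8$. By (6), Lemma 4(c) computes the sign of each translation vector for a coherent orientation. This gives the integer matrices of the differential in (T4), up to signs of generators. Smith normal form gives the homology in eight consecutive degrees, which is $I_*(Y;\mathbb Z)_w$.

This computation halts with the correct answer for every name of every regular $\pi\in O\cap\mathcal P_0$. Lemma 1 removes the oracle. ∎
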